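# Stable minimal spheres in aspherical manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A number of regularity and compactness theorems for harmonic maps assume that the target contains no non-constant harmonic 2-sphere. Examples are the theorems of Lin [L] on stationary maps and those of Lin–Wang [LW] and Cheeger–Haslhofer–Naber [CHN] on the heat flow. The assumption holds when the target has non-positive curvature, and it restricts the topology. Sacks and Uhlenbeck [SU] proved that a closed manifold which is not aspherical contains a harmonic 2-sphere for every Riemannian metric, and a stable one if $\pi_2\neq0$. Their minimizing theory was carried over to compact locally CAT(1) spaces by Breiner, Fraser, Huang, Mese, Sargent and Zhang [BFH], and to spaces with a local quadratic isoperimetric inequality by Meier, Vikman and Wenger [MVW].

Much less is known for aspherical targets. In [CHN, Section 4] it is shown that three-dimensional infranil and solv manifolds with left-invariant metrics contain no harmonic 2-spheres, so non-positive curvature is not necessary. To our knowledge, no topological restriction other than asphericity has been found. This leaves the converse to the Sacks–Uhlenbeck theorem: *does every closed aspherical manifold admit a metric without harmonic 2-spheres?*

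We show that the answer is no. By a *stable minimal 2-sphere* we mean a non-constant harmonic map from $\mathbb S^2$ whose second variation of energy is non-negative. It is a branched minimal immersion, and it is also stable for area [EM].

**Theorem 1.1.** *For every $n\ge6$ there is a closed smooth aspherical $n$-manifold $M$ with the following property. For every Riemannian metric on $M$ there are infinitely many stable minimal 2-spheres in $M$, and their lifts to the universal cover have unbounded diameters.*

*More generally, every compact locally CAT(1) space with fundamental group $\pi_1(M)$ contains conformal harmonic 2-spheres whose lifts have unbounded diameters, each of which minimizes energy among uniformly close maps.*

Dimensions $n\le5$ are not decided here. The theorem comes from a new restriction on the fundamental group. The second-order Dehn function $\delta^{(2)}_G(x)$ of a group $G$ measures the volume needed to fill 2-spheres of area at most $x$; see Appendix A. We write $f_1\preceq f_2$ if $f_1(x)\le Cf_2(Cx)+Cx$ for some $C$.

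**Theorem 1.2.** *Let $N$ be a closed Riemannian manifold with $\pi_2(N)=0$. If the lifts of its stable minimal 2-spheres to the universal cover have bounded diameters, then $\delta^{(2)}_{\pi_1(N)}(x)\preceq e^x$.*

*In particular, a closed Riemannian manifold without stable minimal 2-spheres has $\pi_2=0$ and at most exponential second-order Dehn function.*

Barnard, Brady and Dani [BBD] constructed groups for which $\delta^{(2)}$ is a tower of exponentials, and the reflection trick of Davis [D1] makes them retracts of fundamental groups of closed aspherical manifolds. We take both constructions as given.

Theorem 1.2 has a well-known analogue for curves. Gromov [G, Section 5.C] and Nabutovsky [N] used curve shortening and the counting of loops to produce contractible closed geodesics when the word problem is hard. We borrow the idea of playing a counting bound against a filling function. For spheres there are two difficulties: a sphere of bounded energy need not have bounded diameter, and a sequence of such spheres can bubble. Undecidability is also of no help, since $\delta^{(2)}$ always has a recursive upper bound [P].

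Our main tool is the harmonic replacement construction of [BFH], which has its origins in [J] and [CM]. The key point of [BFH] is that finitely many rounds of replacement produce an equicontinuous family, using only the convexity of small balls in the target. We run the construction on discs whose radii follow the local energy scale, and we keep track of the volume that the sphere encloses. The cutting of necks is close to the use of indecomposable maps in [MVW].

The argument goes as follows. Let $F(A)$ be the largest filling volume of a sphere of energy at most $A$. A sphere whose filling volume is much larger than $2F(A-\varepsilon/4)$ has no thin necks, for otherwise we could cut it into two spheres of smaller energy. Replacement turns it into a sphere covered by $O(A)$ unit balls. Such spheres have only exponentially many combinatorial types. So if $F$ grows too fast, the set of filling volumes has a gap. One replacement changes the filling volume by at most $1$ and therefore cannot cross the gap. Minimizing energy on the far side of the gap gives a stable sphere.

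Section 2 collects what we need about the Dirichlet problem. Section 3 introduces the filling volume and proves the neck estimate. Section 4 contains the replacement construction and the proofs of both theorems. Appendix A compares $F$ with $\delta^{(2)}$. Appendix B, which is independent of the rest, shows that the result of [CHN] on nilmanifolds fails in high dimensions.

## 2. Preliminary results

Throughout, $(X,d)$ is a compact connected length space that is locally CAT(1). After scaling, this includes every closed connected Riemannian manifold. Closed balls in $X$ are denoted $\mathcal B_s(P)$. Fix $\rho\in(0,\pi/4)$ such that all balls of radius at most $2\rho$ are convex and CAT(1). Open balls in the unit sphere $\mathbb S^2$ are denoted $B_s(x)$, and $D$ is the unit disc.

We use the Sobolev spaces of [KS], with the energy normalized to be $\int|\nabla u|^2$ for smooth targets. Energy is conformally invariant and lower semicontinuous, and Sobolev maps with a common trace can be glued [KS, Theorems 1.6.1 and 1.12.3]. A *sphere* is a map $u\in C^0\cap W^{1,2}(\mathbb S^2,X)$. Its energy is $E(u)$ and its energy measure is $\mu_u$.

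For a loop $\gamma:\mathbb S^1\to X$ put $e(\gamma)=\int|\gamma'|^2d\theta$, with $e(\gamma)=\infty$ if $\gamma\notin W^{1,2}$. Let $e_u(x,s)$ be this quantity for $u|_{\partial B_s(x)}$, parametrized by the polar angle. Since $\sin s\le s$,

$$\int_{s_1}^{s_2}e_u(x,s)\,\frac{ds}{s}\le\mu_u\big(B_{s_2}(x)\setminus B_{s_1}(x)\big).\tag{2.1}$$

We identify each side of $\partial B_s(x)$ conformally with $D$, preserving the polar angle.

**Definition 2.1.** A non-constant sphere $u$ is *strongly stable* if $E(u)\le E(u_1)$ for every sphere $u_1$ that is sufficiently close to $u$ in the uniform distance.

We quote the following from [BFH, Lemma 2.2 and Theorem B.2]. Among the maps $D\to\mathcal B_\rho(P)$ having the same trace as a given finite energy map into $\mathcal B_\rho(P)$, there is a unique one of least energy.

**Lemma 2.2 (Dirichlet solution).** *There are constants $\eta_0,c_0>0$ and a modulus of continuity $\sigma$ with the following property. Every loop $\gamma$ with $e(\gamma)\le\eta_0$ has an extension $h\in C^0(\overline D,X)\cap W^{1,2}(D,X)$ such that:*

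1. *$h$ minimizes energy among all maps in $W^{1,2}(D,X)$ with trace $\gamma$;*
2. *$E(h)\le c_0e(\gamma)$, and $h(\overline D)\subset\mathcal B_\ell(\gamma(1))$, where $\ell$ is the length of $\gamma$;*
3. *$d(h(z),h(z'))\le\sigma(|z-z'|)$ for all $z,z'\in\overline D$.*

*Proof.* For $Q\in X$ and $s\le\rho$, define a retraction $\Pi_{Q,s}:X\to\mathcal B_s(Q)$ as follows. A point at distance $t\le2s$ from $Q$ moves along its geodesic to distance $\min\{t,2s-t\}$ from $Q$. All other points go to $Q$. The corresponding map of the model sphere is 1-Lipschitz. By triangle comparison $\Pi_{Q,s}$ is 1-Lipschitz on $\mathcal B_{2s}(Q)$, and hence on the length space $X$.

Choose $\eta_0$ so that $\ell\le\sqrt{2\pi\eta_0}\le\rho/2$, and let $P=\gamma(1)$. Let $c(r,\theta)$ be the point a fraction $r$ of the way from $P$ to $\gamma(e^{i\theta})$. Comparison gives $|\partial_rc|\le\ell$ and $|\partial_\theta c|\le2r|\gamma'|$, so $E(c)\le c_0e(\gamma)$. Let $h$ be the minimizer in $\mathcal B_\rho(P)$ with trace $\gamma$. Then $E(h)\le E(c)$. Composing competitors with $\Pi_{P,\rho}$ proves (1).

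Suppose the trace of $h$ on the boundary of a Lipschitz domain $\Omega\subset D$ lies in $\mathcal B_s(Q)\subset\mathcal B_\rho(P)$, with $s\le\rho$. Replacing $h$ by $\Pi_{Q,s}\circ h$ on $\Omega$ gives another minimizer. By uniqueness, $h(\Omega)\subset\mathcal B_s(Q)$ up to a null set. Taking $\Omega=D$ completes (2).

Let $z\in\overline D$ and let $\delta$ be small. The Courant–Lebesgue lemma gives $s\in(\delta,\sqrt\delta)$ such that $h$ has length at most $C(\log\frac1\delta)^{-1/2}$ on $D\cap\{|y-z|=s\}$. The oscillation of $\gamma$ on $\partial D\cap\{|y-z|\le s\}$ is at most $C\delta^{1/4}$. So on the boundary of $\Omega=D\cap\{|y-z|<s\}$ the trace of $h$ lies in a ball centered in $\mathcal B_{\rho/2}(P)$ whose radius tends to $0$ with $\delta$, uniformly in $z$ and $\gamma$. By the previous paragraph $h(\Omega)$ lies in the same ball. This gives a continuous representative satisfying (3). ∎

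**Lemma 2.3.** *A strongly stable sphere is harmonic, that is, locally energy minimizing, and it is conformal. If $X$ is a Riemannian manifold, it is a stable minimal 2-sphere.*

*Proof.* Given $x$, by (2.1) there are arbitrarily small $s$ with $e_u(x,s)$ arbitrarily small. By Lemma 2.2(2), replacing $u$ on $B_s(x)$ by the Dirichlet solution gives a sphere uniformly close to $u$. Hence $u$ minimizes energy on $B_s(x)$. The Hopf differential of a harmonic map is holomorphic [BFH, Section 3], so it vanishes on $\mathbb S^2$. In the Riemannian case $u$ is smooth by Morrey's theorem, and its second variation is non-negative by Definition 2.1. ∎

## 3. Filling volume and the neck estimate

Fix a closed Riemannian manifold $W$ with $\pi_2(W)=0$, a smooth triangulation of $W$, and a Lipschitz map $\psi:X\to W$. From now on, constants depend only on these data and on $X$ unless we say otherwise.

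The universal cover $\widetilde W$ has $H_2(\widetilde W;\mathbb Z)=0$. For a compactly supported integral 2-cycle $T$ in $\widetilde W$, let $\operatorname{Fill}(T)<\infty$ be the infimum of the masses of compactly supported integral 3-currents with boundary $T$. This is subadditive and invariant under deck transformations.

We use the deformation theorem of Federer–Fleming [FF] for the lifted triangulation; see [E, Section 10.3]. It associates to a Lipschitz 2-cycle $T$ an integral simplicial cycle $z$, supported in the smallest subcomplex containing $T$, with $\|z\|_1+\operatorname{Fill}(T-z)\le C\,\mathbf M(T)$. Here $\|\cdot\|_1$ is the sum of the absolute values of the coefficients. It also shows that a simplicial cycle $z$ bounds a simplicial chain of norm at most $C\operatorname{Fill}(z)$.

For a sphere $u$, let $w:\mathbb S^2\to\widetilde W$ be a lift of $\psi\circ u$, and set

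$$T_u(\omega)=\int_{\mathbb S^2}w^*\omega,\qquad V(u)=\operatorname{Fill}(T_u).$$

Let $\mathcal K(u)$ be the union of the closed simplices that meet the 1-neighborhood of the image of $w$. It is connected. If $a,b\in C^0\cap W^{1,2}(\overline D,X)$ have the same boundary values, $a\cup b$ denotes the sphere obtained by gluing them.

**Lemma 3.1.** *$T_u$ is an integral cycle, and $V$ is invariant under conformal reparametrization. Moreover:*

1. *$V(a\cup b)=V(b\cup a)$ and $V(a\cup c)\le V(a\cup b)+V(b\cup c)$.*
2. *If $\|d(u,u_1)\|_\infty\le1/C$, then $|V(u)-V(u_1)|\le C\|d(u,u_1)\|_\infty\,(E(u)+E(u_1))$.*
3. *There is an integral simplicial cycle $z$ in $\mathcal K(u)$ with $\|z\|_1\le CE(u)$ and $|V(u)-\operatorname{Fill}(z)|\le CE(u)$.*
4. *If a lift of $u$ to $\widetilde X$ has diameter at most $L$, then $V(u)\le C(L)E(u)$.*

*Proof.* If two smooth maps $w,w_1:\mathbb S^2\to\widetilde W$ are uniformly close, the geodesic homotopy between them has volume at most $C\|d(w,w_1)\|_\infty(E(w)+E(w_1))$. A continuous $W^{1,2}$ map $w$ is a limit, uniformly and in $W^{1,2}$, of smooth maps $w_k$. By the closure theorem, $T_u$ is an integral cycle. Summing the homotopies along a rapidly converging subsequence shows that $\operatorname{Fill}(T_u-(w_k)_\#[\mathbb S^2])\to0$.

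Statement (2) follows by approximation. Statement (3) follows from the deformation theorem applied to $w_k$ for large $k$. Conformal invariance is the change of variables formula. For (1), lift the three discs so that their boundaries agree; then $T_{a\cup c}=T_{a\cup b}+T_{b\cup c}$.

In (4), a translate of the cycle $z$ from (3) lies in a finite subcomplex depending only on $L$. The integral cycles of this subcomplex form a lattice of finite rank. Filling a basis of the lattice gives $\operatorname{Fill}(z)\le C(L)\|z\|_1$. ∎

If $CE(u)<1$, the cycle in (3) vanishes. We can therefore fix $\varepsilon>0$ with $2\varepsilon\le\eta_0$ and

$$E(u)\le6\varepsilon\ \Longrightarrow\ V(u)\le1.\tag{3.1}$$

Put $\eta=\min\{\eta_0,\varepsilon/(4c_0)\}$, and define

$$F(A)=\sup\{V(u):E(u)\le A\}.$$

Let $F^{\rm st}(A)$ be the same supremum over strongly stable spheres, with value $0$ if there are none. We do not yet know that $F$ is finite.

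**Lemma 3.2 (One replacement).** *Suppose $r\le1/4$ and $\mu_u(B_{2r}(x))\le\varepsilon$. Then $e_u(x,s)\le\eta_0$ for some $s\in(r,2r)$. Replacing $u$ on $B_s(x)$ by the Dirichlet solution does not increase the energy and changes $V$ by at most $1$.*

*Proof.* By (2.1) we can choose $s$ with $e_u(x,s)\le\varepsilon/\log2\le\eta_0$. Let $a=u|_{B_s(x)}$ and let $h$ be the Dirichlet solution. Then $E(h)\le E(a)\le\varepsilon$. By Lemma 3.1(1) and (3.1), $V$ changes by at most $V(a\cup h)\le1$. ∎

**Lemma 3.3 (Neck estimate).** *Suppose $E(u)\le A$ and $V(u)>2F(A-\varepsilon/4)$. If both sides of $\partial B_s(x)$ carry energy at least $\varepsilon/2$, then $e_u(x,s)>\eta$.*

*Proof.* Suppose not. Write $u=a\cup b$ along this circle, and let $h$ be the Dirichlet solution for the common boundary values. Then $E(h)\le c_0\eta\le\varepsilon/4$. Both $a\cup h$ and $h\cup b$ have energy at most $A-\varepsilon/4$. By Lemma 3.1(1), $V(u)\le2F(A-\varepsilon/4)$, a contradiction. ∎

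Call a sphere *balanced* if $\int y\,d\mu_u(y)=0$ in $\mathbb R^3$. Since $\mu_u$ has no atoms, every sphere can be balanced by a Möbius transformation [H]. Define the energy scale

$$R(x)=\sup\{s\le\tfrac18:\mu_u(B_s(x))\le\varepsilon\}.$$

This function is positive and 1-Lipschitz. If $R(x)<1/8$, then $\mu_u(B_{R(x)}(x))=\varepsilon$.

**Lemma 3.4.** *Let $u$ be balanced, with*

$$E(u)\le A,\qquad V(u)>1+2F(A-\varepsilon/4).\tag{3.2}$$

*Then for all $x\in\mathbb S^2$,*

$$\mu_u(\mathbb S^2\setminus B_1(x))\ge2\varepsilon,\qquad R(x)\ge\min\{\tfrac18,e^{-A/\eta}\}.$$

*Proof.* On $B_1(x)$ we have $x\cdot y\ge1/2$. Balancing therefore gives $\mu_u(B_1(x))\le2\mu_u(\mathbb S^2\setminus B_1(x))$. Since $E(u)>6\varepsilon$ by (3.1), the first inequality follows.

If $R(x)<1/8$, Lemma 3.3 applies to every $s\in(R(x),1)$. Then (2.1) gives $\eta\log(1/R(x))\le A$. ∎

## 4. Harmonic replacement construction

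We prove that, up to an exponential factor, the hardest spheres to fill are the stable ones.

**Theorem 4.1.** *There is a constant $C$ such that, for all $A\ge0$, $F(A)$ is finite and*

$$F(A)\le Ce^{CA}\big(1+F^{\rm st}(A)\big).$$

For $A\le6\varepsilon$ this is (3.1). Fix $A>6\varepsilon$ and assume that $F(A-\varepsilon/4)<\infty$. Constants below are independent of $A$. Since $A$ is bounded below, a bound $Ce^{CA}$ can be written as $e^{CA}$ after increasing $C$.

Let $u$ be a balanced sphere satisfying (3.2), and let $R$ be its energy scale.

**The covering.** Let $r=R/K$, where $K\ge100$ will be fixed in a moment. By the Vitali covering lemma there are points $x_1,\dots,x_m$, with $r_i=r(x_i)$, such that the balls $B_{r_i/10}(x_i)$ are disjoint and the balls $B_{r_i/2}(x_i)$ cover $\mathbb S^2$.

The function $r$ is $\frac1K$-Lipschitz. So if the closures of $B_{2r_i}(x_i)$ and $B_{2r_j}(x_j)$ meet, then $\frac12\le r_i/r_j\le2$. By comparing areas, each of these closed balls meets at most $\Lambda$ of them, itself included, where $\Lambda$ is an absolute constant. Hence we can partition $\{1,\dots,m\}$ into classes $I^1,\dots,I^\Lambda$ such that the closed balls in each class are disjoint.

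Fix $K=100\Lambda$. By Lemma 3.4,

$$m\le C(\min r)^{-2}\le e^{CA}.\tag{4.1}$$

**The replacement.** Set $u^0=u$. Given $u^{l-1}$, obtain $u^l$ by applying Lemma 3.2 in $B_{2r_i}(x_i)$ for each $i\in I^l$. Let $D_i$ be the disc on which the map is replaced, so that

$$B_{r_i}(x_i)\subset D_i\subset B_{2r_i}(x_i).$$

The next claim shows, inductively, that the hypothesis of Lemma 3.2 holds at each step. For $x\in\mathbb S^2$ and $s>0$, write $s^*=s+(R(x)+s)/10$.

**Claim 4.2.** *For $0\le l\le\Lambda$,*

$$\mu_{u^l}(B_s(x))\le\mu_u(B_{s^*}(x)),\qquad\mu_{u^l}(B_{s^*}(x))\ge\mu_u(B_s(x))-\big(E(u)-E(u^l)\big).$$

*In particular, $\mu_{u^l}(B_{2r_i}(x_i))\le\varepsilon$ for all $i$.*

*Proof.* If $D_i$ meets $B_s(x)$, then $Kr_i=R(x_i)\le R(x)+s+2r_i$. Hence $4r_i\le5(R(x)+s)/K$. It follows that $D_i\subset B_{s'}(x)$, where $s'$ is defined by

$$R(x)+s'=(1+5/K)(R(x)+s).$$

Let $U$ be the union of $B_s(x)$ and those $D_i$, $i\in I^l$, that meet it. Then $B_s(x)\subset U\subset B_{s'}(x)$. Every $D_i$ with $i\in I^l$ is either contained in $U$ or disjoint from it. The energy does not increase on any of these discs, so

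$$0\le\mu_{u^{l-1}}(U)-\mu_{u^l}(U)\le E(u^{l-1})-E(u^l).$$

This gives both inequalities for a single round, with $s'$ in place of $s^*$. Now iterate, using $(1+5/K)^\Lambda\le e^{1/20}<11/10$.

For the last assertion, note that $x=x_i$ and $s=2r_i$ give $s^*<R(x_i)$. ∎

Write $\hat u=u^\Lambda$. It is obtained from $u$ by $m$ single replacements, so

$$E(\hat u)\le E(u),\qquad|V(\hat u)-V(u)|\le m.\tag{4.2}$$

The next claim is a version with variable radii of the equicontinuity argument in [BFH, Section 4].

**Claim 4.3.** *For all $x\in\mathbb S^2$ and $0<\delta\le1/4$, the oscillation of $\hat u$ on $B=B_{\delta r(x)}(x)$ is at most $2\Lambda\sigma(C\delta)$.*

*Proof.* Choose $i$ with $x\in B_{r_i/2}(x_i)$. Then $r(x)\le2r_i$, so $B\subset D_i$. At most $\Lambda$ discs $D_j$ meet $B$, and each has $r_j\ge r_i/2$. By Lemma 2.2(3), the Dirichlet solution on such a disc oscillates by at most $\sigma(C\delta)$ on $B\cap\overline{D_j}$.

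Immediately after the replacement on $D_i$, the oscillation on $B$ is thus at most $\sigma(C\delta)$. Consider a later replacement on a disc $D_j$ that meets $B$. If $B\subset D_j$, the same bound holds afterwards. Otherwise $B$ contains a point of $\partial D_j$, where the map does not change. The new image of $B$ then lies within $\sigma(C\delta)$ of the old one, and the oscillation increases by at most $2\sigma(C\delta)$. ∎

**Claim 4.4.** *Suppose in addition that $V(u)>1+2F(A-\varepsilon/4)+m$. Then the image of a lift $\tilde u:\mathbb S^2\to\widetilde X$ of $\hat u$ is covered by at most $CA$ balls of radius $6$.*

*Proof.* By (4.2), $V(\hat u)>2F(A-\varepsilon/4)$. So Lemma 3.3 applies to $\hat u$. The same inequality forces $E(\hat u)>A-\varepsilon/4$, and therefore

$$E(u)-E(\hat u)<\varepsilon/4.\tag{4.3}$$

Fix $\delta\le1/4$ with $2\Lambda\sigma(C\delta)\le\rho$. Balls of radius $\rho$ lift to $\widetilde X$, so Claim 4.3 gives

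$$d(\tilde u,\tilde u(x))\le1\quad\text{on }\overline{B_{\delta r(x)}(x)}.\tag{4.4}$$

The set $\{R=1/8\}$ is covered by a bounded number of these balls. Its image is therefore covered by a bounded number of unit balls.

Now let $R=R(x)<1/8$ and $s\in(2R,4R)$. Since $R^*<2R$, Claim 4.2 and (4.3) give

$$\mu_{\hat u}(B_s(x))\ge\mu_u(B_R(x))-\varepsilon/4=3\varepsilon/4.$$

Since $s^*<1$, they also give, with Lemma 3.4,

$$\mu_{\hat u}(\mathbb S^2\setminus B_s(x))\ge E(u)-\varepsilon/4-\mu_u(B_1(x))\ge\varepsilon.$$

By Lemma 3.3,

$$e_{\hat u}(x,s)>\eta\qquad\text{for all }s\in(2R,4R).\tag{4.5}$$

Put

$$\phi=\min\{d(\tilde u,\tilde u(x)),3\},\qquad\alpha=\mu_{\hat u}(\{\phi<3\}).$$

Then $\int|\nabla\phi|^2\le\alpha$. We show that $\alpha$ is bounded below by a positive constant.

Let $\bar\phi(s)$ be the mean of $\phi$ over $\partial B_s(x)$. By (4.4), $\bar\phi(\delta R/K)\le1$. The Cauchy–Schwarz inequality gives

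$$\bar\phi(s)\le1+C\sqrt{\alpha\log(4K/\delta)}\qquad\text{for }s\in(2R,4R).$$

Let $J$ be the set of $s\in(2R,4R)$ for which $\phi|_{\partial B_s(x)}\in W^{1,2}$ and $\int|\partial_\theta\phi|^2d\theta<1/(2\pi)$. On these circles $\phi$ oscillates by less than $1$. The complement of $J$ in $(2R,4R)$ has $ds/s$-measure at most $2\pi\alpha$.

There is thus a constant $\alpha_0>0$ such that, if $\alpha\le\alpha_0$, then $\bar\phi\le2$ on $(2R,4R)$ and $J$ has $ds/s$-measure at least $\frac12\log2$. In that case the circles $\partial B_s(x)$ with $s\in J$ lie in $\{\phi<3\}$. By (4.5),

$$\alpha\ge\int_Je_{\hat u}(x,s)\frac{ds}s\ge\frac\eta2\log2.$$

In either case $\alpha\ge\alpha_1:=\min\{\alpha_0,\frac\eta2\log2\}$.

Points of $\tilde u(\{R<1/8\})$ at mutual distance at least $6$ have disjoint open 3-balls. The preimage of each such ball carries energy at least $\alpha_1$. A maximal collection of such points therefore has at most $A/\alpha_1$ elements, and the claim follows. ∎

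**Claim 4.5.** *There is a constant $b>0$ such that, with $Q=e^{bA}$, the set*

$$\{V(u):E(u)\le A,\ V(u)>2F(A-\varepsilon/4)+Q\}$$

*is contained in a union of at most $Q$ closed intervals of length at most $Q$. In particular, $F(A)<\infty$.*

*Proof.* We may assume that $u$ is balanced. By (4.1), Claim 4.4 applies if $b$ is large. The map $\psi$ lifts to a Lipschitz map $\widetilde X\to\widetilde W$, so the connected subcomplex $\mathcal K(\hat u)$ has at most $CA$ simplices. By Lemma 3.1(3) and (4.2), it carries a cycle $z$ with

$$\|z\|_1\le CA,\qquad|V(u)-\operatorname{Fill}(z)|\le m+CA\le e^{CA}.$$

The triangulation of $\widetilde W$ has bounded valence and finitely many orbits of simplices. A connected subcomplex with at most $k$ simplices can be encoded by a walk of length at most $2k$ through incident simplices. So there are at most $C^k$ such subcomplexes up to deck transformations. Each carries at most $8^k$ integral chains of norm at most $k$.

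Taking $k$ of order $A$, we see that $\operatorname{Fill}(z)$ has at most $e^{CA}$ possible values. Now choose $b$ large. ∎

By induction from (3.1), $F$ is finite everywhere. For $A>6\varepsilon$ there are two possibilities.

**CASE 1:** $F(A)\le2F(A-\varepsilon/4)+11Q^2$.

**CASE 2:** $F(A)>2F(A-\varepsilon/4)+11Q^2$.

In **CASE 2** we construct a strongly stable sphere $u$ with $E(u)\le A$ and $V(u)\ge F(A)-10Q^2$.

The interval $(F(A)-10Q^2,F(A))$ lies above $2F(A-\varepsilon/4)+Q$. Remove from it the intervals of Claim 4.5. At most $Q+1$ intervals remain, of total length at least $9Q^2$, so one of them has length greater than $4$. Hence there is $v$ such that

$$[v,v+2]\subset(F(A)-10Q^2,F(A))$$

and no sphere of energy at most $A$ has $V\in[v,v+2]$. Consider the class

$$\mathcal C=\{u:E(u)\le A,\ V(u)>v\}=\{u:E(u)\le A,\ V(u)>v+2\}.$$

It is non-empty because $v+2<F(A)$. It is invariant under Möbius transformations, and its members satisfy (3.2). By Lemma 3.2 and the two descriptions of $\mathcal C$, it is invariant under a single replacement. Consequently $\hat u\in\mathcal C$ for every balanced $u\in\mathcal C$, however large $m$ may be.

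Choose balanced $u_j\in\mathcal C$ with $E(u_j)\to\inf_{\mathcal C}E$. The maps $\hat u_j$ form another minimizing sequence in $\mathcal C$. They are equicontinuous, by Claim 4.3 and the lower bound for $R$ in Lemma 3.4. Since $X$ is compact, a subsequence converges uniformly to a continuous map $u$.

By lower semicontinuity, $u$ is a sphere with $E(u)\le\inf_{\mathcal C}E$. By Lemma 3.1(2), $V(u)\ge v+2$. So $u$ is non-constant, belongs to $\mathcal C$, and minimizes energy in $\mathcal C$.

Suppose that $u_1$ is a sphere with $E(u_1)<E(u)$. If $u_1$ is uniformly close enough to $u$, Lemma 3.1(2) gives $V(u_1)>v$. Then $u_1\in\mathcal C$, which is impossible. Thus $u$ is strongly stable, as required.

*Proof of Theorem 4.1.* In both cases,

$$F(A)\le2F(A-\varepsilon/4)+F^{\rm st}(A)+11e^{2bA}\qquad(A>6\varepsilon).$$

Apply this $k\le4A/\varepsilon$ times, until the argument of $F$ is at most $6\varepsilon$. Since $F^{\rm st}$ is non-decreasing, (3.1) gives $F(A)\le2^k\big(1+F^{\rm st}(A)+11e^{2bA}\big)$. ∎

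**Corollary 4.6.** *Suppose that $\psi$ induces an isomorphism of fundamental groups, and that the lifts of the strongly stable spheres of $X$ have bounded diameters. Then $\delta^{(2)}_{\pi_1(W)}(x)\preceq e^x$.*

*Proof.* Lemma 3.1(4) gives $F^{\rm st}(A)\le CA$. By Theorem 4.1, $F$ grows at most exponentially. Now apply Lemma A.1. ∎

*Proof of Theorem 1.2.* Scale $N$ so that it is locally CAT(1), and take $X=W=N$ and $\psi=\mathrm{id}$. The first assertion follows from Lemma 2.3 and Corollary 4.6. If $\pi_2(N)\ne0$, some non-trivial free homotopy class of spheres contains an energy minimizer [SU, Theorem 5.9], which is stable. This gives the second assertion. ∎

*Proof of Theorem 1.1.* We use four known results.

1. There is a group $G$ with a finite three-dimensional $K(G,1)$ such that $\exp(\exp x)\preceq\delta_G^{(2)}(x)$. This is the group $G_2$ of [BBD, Theorem 1.1]. The three-dimensional complex is the one used for the lower bound in Section 5 of that paper.
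2. A finite three-dimensional complex is homotopy equivalent to a finite polyhedron in $\mathbb R^6$. This is due to Stallings; see [DR].
3. A compact smooth aspherical $n$-manifold with boundary is a retract of a closed smooth aspherical $n$-manifold [D1], [D2, Section 11.1].
4. If $G$ is a retract of a group $\Gamma$ of type $F_3$, then $\delta^{(2)}_G\preceq\delta^{(2)}_\Gamma$ [AWP].

Let $n\ge6$. By (1) and (2), a smooth regular neighborhood in $\mathbb R^n$ of a suitable polyhedron is a compact aspherical manifold with fundamental group $G$. Let $M$ be the closed manifold given by (3). By (4),

$$\exp(\exp x)\preceq\delta^{(2)}_{\pi_1(M)}(x).\tag{4.6}$$

Let $X$ be a compact locally CAT(1) space with $\pi_1(X)\cong\pi_1(M)$, and let $W$ be $M$ with any fixed metric. The space $X$ is an absolute neighborhood retract and $W$ is aspherical, so the isomorphism is induced by a continuous map $X\to W$. Embed $W$ in a Euclidean space, approximate this map uniformly by a Lipschitz map, and project to $W$. We obtain a Lipschitz map $\psi$ in the same homotopy class.

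By (4.6) and Corollary 4.6, the strongly stable spheres of $X$ have lifts of unbounded diameter. Lemma 2.3 completes the proof. For the first assertion of the theorem, take $X$ to be $M$ with a multiple of the given metric. ∎

## Appendix A. The second-order Dehn function

We use the definitions in [BBD, Section 2]. A map from a $k$-manifold to the $k$-skeleton of a complex is *admissible* if the preimage of the open $k$-cells is a disjoint union of open balls, each mapped homeomorphically onto a cell. Its volume is the number of these balls.

Let $W$ be triangulated with $\pi_2(W)=0$. Then $\delta^{(2)}_{\pi_1(W)}(x)$ is the supremum, over admissible maps $s:\mathbb S^2\to\widetilde W$ of volume at most $x$, of the least volume of an admissible extension to the 3-ball. Up to the equivalence defined by $\preceq$, it depends only on the group [AWP].

**Lemma A.1.** *If $\psi:X\to W$ induces an isomorphism of fundamental groups, then $\delta^{(2)}_{\pi_1(W)}\preceq F$.*

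*Proof.* Let $s$ be an admissible sphere of volume at most $k$, where $k\ge1$, and let $[s]$ be its simplicial cycle. By the Hurewicz theorems, $\pi_2(\widetilde W^{(2)})$ is the group of 2-cycles and $\pi_3(\widetilde W^{(3)},\widetilde W^{(2)})$ is the group of 3-chains. So if $[s]$ bounds a chain of norm $p$, then $s$ has an admissible extension of volume $p$. By the deformation theorem, it suffices to show that

$$\operatorname{Fill}([s])\le F(Ck)+Ck.$$

Homotope $s$ within the 2-skeleton so that at most $k$ disjoint closed discs map homeomorphically onto triangles and the rest of the sphere maps into the 1-skeleton. Relative simplicial approximation then makes $s$ simplicial, for some triangulation of the domain, with at most $k$ non-degenerate triangles. The cycle $[s]$ is unchanged.

Let $g_0$ and $g_1$ be the piecewise flat metrics with unit edges on the domain and on $\widetilde W^{(2)}$. For small $\tau>0$, the polyhedral metric $s^*g_1+\tau g_0$ has area at most $k$, and $s$ is 1-Lipschitz with respect to it. A polyhedral sphere is conformally equivalent to $\mathbb S^2$. In this conformal parametrization $s$ is continuous and has energy at most $2k$. (This is the device used in Morrey's $\varepsilon$-conformality lemma.)

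Choose a Lipschitz map $\chi:W^{(2)}\to X$ inducing the inverse of $\psi_*$. To construct it, send the edges to Lipschitz paths and fill the resulting null-homotopic loops by fine subdivision and geodesic coning. Since $\pi_2(W)=0$, the map $\psi\circ\chi$ is homotopic to the inclusion, and we fix a Lipschitz homotopy.

Let $u$ be the composition of $s$, the covering projection, and $\chi$. Then $E(u)\le Ck$. The lifted homotopy, applied to the cycle $[s]$, gives a 3-chain of mass at most $Ck$ with boundary $T_u-[s]$. Hence $\operatorname{Fill}([s])\le V(u)+Ck\le F(Ck)+Ck$. ∎

## Appendix B. A nilmanifold containing a minimal sphere

The absence of harmonic spheres in three-dimensional nilmanifolds with left-invariant metrics [CHN, Section 4] does not persist in high dimensions. The example below uses symmetry in place of replacement, and we make no claim of stability.

**Theorem B.1.** *There is a closed 12-dimensional nilmanifold, with a metric induced by a left-invariant metric, that contains an immersed minimal 2-sphere.*

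*Proof.* Let $\mathcal A=t\mathbb R[t]/(t^5)$, and let $\mathfrak n=\mathbb R^3\otimes\mathcal A$ with bracket

$$[\xi\otimes a,\xi'\otimes a']=(\xi\times\xi')\otimes aa'.$$

This is a nilpotent Lie algebra of dimension 12 with rational structure constants. By Malcev's theorem, the simply connected group $\mathcal N$ has a cocompact lattice. It suffices to find a minimal sphere in $\mathcal N$.

An inner product $q$ on $\mathcal A$, tensored with the Euclidean one, defines a left-invariant metric on which $SO(3)$ acts by isometric automorphisms. The equivariant maps $\mathbb S^2\to\mathcal N$ are exactly

$$u_h(x)=\exp(x\otimes h),\qquad h\in\mathcal A.$$

For $\xi\perp x$, the formula for the differential of $\exp$ gives

$$u_h^{-1}du_h(\xi)=\xi\otimes\sin h-(x\times\xi)\otimes(1-\cos h).$$

Thus $u_h$ is conformal, and

$$E(u_h)=8\pi\big(q(\sin h,\sin h)+q(1-\cos h,1-\cos h)\big).$$

The tension field of $u_h$ is equivariant, so it is the velocity of a variation within this family. Hence $u_h$ is harmonic if $h$ is a critical point of this function.

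Take $h=t$, and put $\mathsf s=\sin t$ and $\mathsf c=1-\cos t$. Write a variation of $h$ as $y/\cos t$ with $y\in\mathcal A$. The critical point equation becomes

$$q(\mathsf s,y)+q(\mathsf c,y\tan t)=0\qquad\text{for all }y\in\mathcal A.\tag{B.1}$$

Modulo $t^5$,

$$\mathsf s=t-\tfrac{t^3}6,\qquad\mathsf c=\tfrac{t^2}2-\tfrac{t^4}{24},\qquad\mathsf c\tan t=\tfrac{t^3}2,\qquad\mathsf s\tan t=t^2+\tfrac{t^4}6.$$

These four elements form a basis of $\mathcal A$. Let $\lambda$ be the linear functional taking the values $0,1,0,-1$ on them, and put $\kappa(y)=-\lambda(y\tan t)$. Then $\kappa(\mathsf s)=\lambda(\mathsf c)=1$ and $\kappa(\mathsf c)=\lambda(\mathsf s)=0$.

Choose $q$ so that $\mathsf s,\mathsf c$ are orthonormal and orthogonal to $\ker\kappa\cap\ker\lambda$. Then $q(\mathsf s,\cdot)=\kappa$ and $q(\mathsf c,\cdot)=\lambda$, so (B.1) holds. The map $u_t$ is a conformal harmonic embedding of $\mathbb S^2$ in $\mathcal N$. ∎
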